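# Toric singularities in the moduli of Kähler–Einstein Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a representation of an algebraic torus. We construct a smooth Kähler–Einstein Fano manifold whose deformation space is $V$, up to a trivial summand. It follows that every normal toric singularity appears on the moduli space of Kähler–Einstein Fano manifolds. As an example, we give a Kähler–Einstein Fano manifold whose general deformation has no holomorphic vector field and no Kähler–Einstein metric.

## 1. Introduction

A Fano manifold $X$ carries a Kähler–Einstein (KE) metric exactly when it is K-polystable [CDS, Ti2]. The nearby KE manifolds are then governed by the representation of $\mathrm{Aut}(X)$ on $H^1(X,\Theta_X)$, and their moduli space is locally the affine quotient of this representation [Sz, LWX]. In the spirit of Vakil's Murphy's law [Va], one would like to know which representations, and which singularities, really occur.

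At points given by *singular* Fano varieties, the K-moduli space can be reducible or non-reduced. This was shown by Kaloghiros–Petracci [KP], Petracci [Pe] and Petracci–Villa [PV], using deformations of singular toric varieties. Their method does not reach smooth Fano varieties, since the smooth toric ones are rigid. At a smooth Fano variety the moduli space has a reductive quotient singularity, hence one of klt type [BGLM]. In the converse direction we know only of particular examples, such as the Mukai–Umemura threefold [Ti1] and other threefolds studied in [A+].

We answer the question completely for representations of tori: all of them occur.

### 1.1. A typical example

We begin with an explicit family showing one of the phenomena that follow. Consider $\mathbb P^5_s\times\mathbb P^9_x\times\mathbb P^{15}_{y,y'}$ and the complete intersections
$$X_{g,h}:\qquad \sum_{i=1}^6 s_iy'_i=0,\qquad \sum_{j=1}^{10}g_j(x)\,y_j+\sum_{i=1}^6h_i(x)\,y'_i=0,$$
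where the $g_j,h_i$ are quartics and the $g_j$ have no common zero. These are Fano manifolds of dimension $27$.

**Theorem 1.1.1.** *The member given by $g_j=x_j^4$ and $h_i=0$ is KE. The general member has no nonzero holomorphic vector field and no KE metric.*

**Remark 1.1.2.** The non-KE deformations of the Mukai–Umemura threefold found by Tian are special in their family. In dimension three, a family with one smooth KE member always has a KE general member [A+].

### 1.2. General results

**Theorem 1.2.1.** *Let $V$ be a faithful representation of an algebraic torus $T$. There exist a KE Fano manifold $X$, with $\mathrm{Aut}^0(X)$ a torus, and a surjective homomorphism $\mathrm{Aut}(X)\to T$ such that*
$$H^1(X,\Theta_X)\simeq V\oplus\mathbb C^N$$
*as representations of $\mathrm{Aut}(X)$. Here the action on $\mathbb C^N$ is trivial.*

**Corollary 1.2.2.** *Every normal affine toric singularity occurs, up to a smooth factor, on the K-moduli space at a point given by a smooth KE Fano manifold. In particular, this space need not be $\mathbb Q$-Gorenstein at such a point.*

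Call a finite family of weights *balanced* if it satisfies a linear relation with all coefficients positive. We regard the empty family as balanced.

**Corollary 1.2.3.** *A small deformation $X_t$ of the manifold $X$ above is KE if and only if the weights occurring in the $V$-component of $t$ form a balanced family. In particular, the KE locus of a Kuranishi space can be a linear subspace of any codimension.*

**Remark 1.2.4.** We do not treat non-abelian groups, and we have no useful control on $N$ or on $\dim X$.

The manifold $X$ is a bundle. Its fibre is KE and has many deformation weights. Twisting the fibre over a base removes all weights outside a chosen linear subspace. As in Koiso–Sakane [KS], the twisting creates a Futaki invariant. Cancelling it exactly is a Diophantine problem, which we solve with a theorem of Kamke.

### 1.3. Plan of the paper

Section 2 recalls the results that we use. The fibre is built in Section 3 and the bundle in Section 4. The statements above are proved in Section 5.

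## 2. Stability and deformations

### 2.1. The local model

The following combines [Sz, LWX] with the slice theorem [AHR], applied to the K-moduli stack [ABHX].

**Theorem 2.1.1.** *Let $X$ be a KE Fano manifold. Put $G=\mathrm{Aut}(X)$, which is reductive, and $W=H^1(X,\Theta_X)$. The small deformations $X_t$ are parametrized by small $t\in W$, and:*

1. *$X_t$ is KE if and only if the orbit $G\cdot t$ is closed.*
2. *$\mathrm{Aut}(X_t)=G_t$ and $H^1(X_t,\Theta)=W/\mathfrak g\cdot t$. Moreover $X_t$ is joined to $X$ by a $G_t$-equivariant family.*
3. *The germ of the K-moduli space at $X$ is that of $W/\!/G$ at the origin.*

When $G^0$ is a torus, the orbit of $t$ is closed exactly when the weights occurring in $t$ are balanced. This form of the criterion is used for toric manifolds by Rollin–Tipler [RT].

### 2.2. Valuations

For a valuation $v$ on a log Fano pair, let $A(v)$ be its log discrepancy and $S(v)=\lim S_m(v)$ its expected vanishing order. Put $\beta=A-S$. For another polarization $L$ we write $S_L$. A real cocharacter $\xi$ of an acting torus defines a valuation $\mathrm{wt}_\xi$. It also defines a twist $v_\xi$ of each invariant valuation $v$. For an $m$-anticanonical section $s$ of weight $u$,
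$$v_\xi(s)=v(s)+\langle u,\xi\rangle+m\big(A(v_\xi)-A(v)\big).\tag{1}$$
We use the following facts.

- **(V1)** [Zh2] Let a reductive group $G$ act on a log Fano pair. Suppose that $\beta(v)\ge0$ for all $G$-invariant divisorial $v$, with equality only for valuations $\mathrm{wt}_\xi$. Then the pair is K-polystable.
- **(V2)** [Li] Let $F$ be KE, with $\mathrm{Aut}^0(F)$ a torus. There is $\delta>1$ such that every invariant divisorial $v$ has a twist with $A(v_\xi)\ge\delta S(v_\xi)$.
- **(V3)** [BJ] Given $\varepsilon>0$, we have $S_m\le(1+\varepsilon)S$ on all valuations with $A<\infty$, once $m$ is large.
- **(V4)** [LZ, Zh2] A Fano double cover of $Z$ branched along $D$ is K-polystable if and only if $(Z,\frac12D)$ is.
- **(V5)** [BBJ] If some Kähler form $\omega\in2\pi c_1(L)$ satisfies $\mathrm{Ric}\,\omega\ge3\omega$, then $A(E)\ge3S_L(E)$ for every divisor $E$ over the manifold.

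## 3. Fano manifolds with prescribed weights

### 3.1. A symmetric model

Let $n\ge6$, $a=n-1$ and $b=n-2$. Define $F\subset\mathbb P^{n-1}_x\times\mathbb P^{n-1}_y\times\mathbb P^{n-1}_z$ by
$$f_1=\sum x_i^ay_i=0,\qquad f_2=\sum y_i^bz_i=0.$$
This is an iterated projective bundle with $-K_F=\mathcal O(1,1,n-1)$, so it is Fano.

The torus $\mathbb T=(\mathbb C^*)^n/\mathbb C^*$ acts on $F$, with weights $e_i,\,-ae_i,\,abe_i$ on $x_i,y_i,z_i$. We identify its characters and its real cocharacters with vectors of coordinate sum zero. Let $\mathcal W_d$ be the set of characters with exactly one negative coordinate, that coordinate being at least $-d$.

**Lemma 3.1.1.** *We have $\mathrm{Aut}(F)=\mathbb T\rtimes\mathfrak S_n$. The nonzero weights of $H^1(F,\Theta)$, with multiplicity, form the disjoint union of $\mathcal W_a$ and $-a\mathcal W_b$, with some multiples of roots $e_i-e_j$ removed.*

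*Proof.* By the Koszul, Euler and normal sequences, $H^0(F,\Theta)$ and $H^1(F,\Theta)$ are the kernel and cokernel of
$$\mathfrak{pgl}_n^{\oplus3}\longrightarrow H^0(\mathcal O_F(a,1,0))\oplus H^0(\mathcal O_F(0,b,1)).$$
The monomials $y_ix^I$ and $z_iy^I$ have weights $I-ae_i$ and $-a(I-be_i)$. The off-diagonal vector fields have nonzero images. Their weights are pairwise distinct multiples of roots. The diagonal part of the kernel is $\mathrm{Lie}\,\mathbb T$. This gives the weights, and shows that $\mathrm{Aut}^0(F)=\mathbb T$.

Each projection of $F$ to a product of two factors contracts a curve. Hence the three hyperplane classes span the nef cone, and an automorphism permutes them. The third is singled out by $-K_F$. The first is distinguished from the second because $\mathbb T$ acts faithfully on $\mathbb P_x$ and not on $\mathbb P_y$. So an automorphism is linear on each factor. It normalizes $\mathbb T$, hence modulo $\mathbb T\rtimes\mathfrak S_n$ it is the identity on $\mathbb P_x$. It is then diagonal on the other two factors, and the equations force it to be trivial. ∎

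The next argument is close to that of Süß [Su].

**Lemma 3.1.2.** *$F$ is KE.*

*Proof.* Let $E$ be an $\mathrm{Aut}(F)$-invariant prime divisor over $F$. Its centre is irreducible and $\mathfrak S_n$-invariant. So it meets the open set $U$ where no coordinate vanishes. Put $p_i=x_i^ay_i$ and $q_i=y_i^bz_i$. Then $U\simeq\mathbb T\times U_0$, where $U_0$ is open in $\{\sum p_i=0\}\times\{\sum q_i=0\}=\mathbb P^{n-2}\times\mathbb P^{n-2}$.

An eigensection of $-mK_F$ is a combination of monomials
$$x^Iy^Jz^K=x^\mu\,p^{(I-\mu)/a}\,q^K,\qquad \mu=I-aJ+abK\ \text{fixed},\quad |I|=|J|=m.$$
Here $I_i\ge0$ and $K_i\ge(\mu_i-m)/ab$. So on $U$ the section is a unit times a polynomial of degree at most $m/a$ in $p$ and at most $((n-1)m+am)/ab=2m/b$ in $q$. Its multiplicity at points of $U$ is therefore at most $3m/b$. Hence its order along $E$ is at most $3mA(E)/b$. Thus $S(E)\le3A(E)/b<A(E)$, and (V1) applies. ∎

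Let $\nu$ be the Duistermaat–Heckman probability measure of $(F,-K_F)$. Cocharacters are linear functions on its support.

**Lemma 3.1.3.** *The moments of $\nu$ are rational. There are constants $c_2,c_3>0$ such that*
$$\int\ell\,d\nu=0,\qquad\int\ell^2d\nu=c_2\sum\ell_i^2,\qquad\int\ell'\ell^2d\nu=c_3\sum\ell'_i\ell_i^2 .$$

*Proof.* The form of these identities follows from $\mathfrak S_n$-invariance, and clearly $c_2>0$. Put
$$\phi(\alpha,\ell)=\sum_k\frac{h_k(\ell)\,\alpha^{n-1+k}}{(n-1+k)!},$$
where $h_k$ is the complete symmetric polynomial. The equations $f_1,f_2$ have weight zero. So by the Koszul complex, $\int e^\ell d\nu$ is a positive rational multiple of
$$(a\partial_1+\partial_2)(b\partial_2+\partial_3)\big[\phi(\alpha_1,\ell)\,\phi(\alpha_2,-a\ell)\,\phi(\alpha_3,ab\ell)\big]$$
evaluated at $\alpha=(1,1,n-1)$. This proves rationality.

Since $h_1=0$ and $h_3=\frac13\sum\ell_i^3$, the constant $c_3$ is a positive multiple of $J_1-a^3J_2+a^3b^3J_3$. Here $J_k>0$ is the value of the same operator on $\alpha_k^3(\alpha_1\alpha_2\alpha_3)^{n-1}$. Comparing term by term,
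$$\frac{J_3}{J_2}\ge(n-1)^3\,\frac{(n-1)(n-2)}{(n+1)(n+2)}>1.$$
Hence $c_3>0$. ∎

### 3.2. Selecting the weights

Let $\chi_1,\dots,\chi_r$ be the nonzero weights of $V$, with multiplicity. They generate the character lattice $M$ of $T$. We may assume that $V$ has no trivial summand and that $r\ge1$.

**Proposition 3.2.1.** *For large $n$, there are a KE deformation $F'$ of $F$, with $\mathrm{Aut}^0(F')=\mathbb T'\subset\mathbb T$, and a subtorus $\mathbb S\subset\mathbb T'$ with the following properties. We write $\mathfrak s\subset\mathfrak t'$ for the spaces of real cocharacters.*

1. *The sum of the nontrivial $\mathbb T'$-weight spaces of $H^1(F',\Theta)^{\mathbb S}$ is isomorphic to $V$. The group $\mathrm{Aut}(F')$ acts on it through $T$, and $\mathbb T'\to T$ is onto.*
2. *For each nonzero $\ell'\in\mathfrak t'\cap\mathfrak s^\perp$, the quadratic form $\ell\mapsto\int\ell'\ell^2d\nu$ takes both signs on $\mathfrak s$.*

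*Proof.* **The construction.** Reserve $5r$ coordinates $e_{j1},\dots,e_{j5}$, which we call *basic*. Let $\epsilon_j,\epsilon'_j$ be a basis of $\mathbb Z^{2r}$. Define $\Phi:\mathbb Z^{5r}\to\mathbb Z^{2r}\oplus M\oplus M$ by sending $e_{j1},\dots,e_{j5}$ to
$$(\epsilon_j,0,0),\quad(\epsilon_j,\chi_j,0),\quad(\epsilon_j,0,\chi_j),\quad(\epsilon'_j,0,0),\quad(\epsilon'_j,0,\chi_j).$$
Write a basis of $\ker\Phi\ne0$ as $P_k-P'_k$, where the vectors $P_k,P'_k$ have positive entries. They have a common coordinate sum $d_k$. By adding the same vector to $P_k$ and $P'_k$, we arrange three things:

- the $d_k$ are distinct;
- the entries of $P_1$ are distinct;
- $P'_1$ is not a permutation of $P_1$.

Reserve two more coordinates $e_k^\pm$ for each $k$. The remaining coordinates are called *free*. For a large prime $p$ and $n\gg p$, put
$$\lambda_k=P_k+pe_k^+-(p+d_k)e_k^-,\qquad\lambda'_k=P'_k+pe_k^+-(p+d_k)e_k^-,$$
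$$u_j=(a-1)e_{j2}+e_{j3}-ae_{j1}.$$
Then $\lambda_k,\lambda'_k\in\mathcal W_b$, while $u_j\in\mathcal W_a\setminus\mathcal W_b$. Also $\Phi(u_j)=(0,(a-1)\chi_j,\chi_j)$.

Let $\Gamma$ be the real span of the $\lambda_k,\lambda'_k$, and let $\Lambda=\Gamma+\sum\mathbb Ru_j$. Choose a small $t\in H^1(F,\Theta)$ whose weights are exactly $\lambda_k,\lambda'_k,-a\lambda_k,-a\lambda'_k$. This family is balanced. So $F'=F_t$ is KE, and $\mathfrak t'=\Gamma^\perp$. Define $\mathbb S$ by $\mathfrak s=\Lambda^\perp$.

**Proof of (1).** We claim that every $\lambda\in\Lambda\cap\mathcal W_a$ lies in $\Gamma$ or equals some $u_j$. Write $\lambda=\sum\kappa_k\lambda_k+\pi$, with $\pi$ supported on the basic coordinates and $\Phi(\pi)=(0,(a-1)\chi,\chi)$. The $\kappa_k$ are integers, because $p$ and $p+d_k$ are coprime. Hence $\pi$ is integral and $\chi\in M$.

Suppose that some $\kappa_k\ne0$. Then the negative coordinate of $\lambda$ is $e_k^+$ or $e_k^-$, and the other $\kappa$'s vanish. The basic coordinates of $\lambda$ are nonnegative with sum $\kappa_kd_k$, so $0<\kappa_k\le a/p$. Thus $\|\pi\|_1\le2ad_k/p$. It follows that $\|(a-1)\chi\|\le Ca/p$, with $C$ independent of $n$ and $p$. For $p$ large this forces $\chi=0$, and so $\lambda\in\Gamma$.

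Suppose now that all $\kappa_k$ vanish. The coordinates of $\lambda$ sum to zero on each group $\{j1,j2,j3\}$ and on each group $\{j4,j5\}$. Only one coordinate is negative, so $\lambda$ is supported on a single group. The condition on $\Phi(\lambda)$ excludes the second kind of group. On the first kind it makes $\lambda$ an integer multiple of $u_j$, hence equal to $u_j$. This proves the claim.

By Lemma 3.1.1 and Theorem 2.1.1(2), the nontrivial weight spaces in (1) are therefore the $r$ lines spanned by the monomials of weights $u_j$. Modulo $\Gamma$, the $u_j$ satisfy exactly the linear relations of the $\chi_j$. So $\mathbb T'$ acts on these lines through a surjection onto $T$.

Now let $(\tau,\sigma)\in\mathbb T\rtimes\mathfrak S_n$ fix $t$. Then $\sigma$ permutes the $\lambda_k,\lambda'_k$. By the choice of the $d_k$ and of $P_1$, it fixes every coordinate that is not free. Hence $\lambda_k(\tau)=\lambda'_k(\tau)=1$, so $\tau$ is killed by $\ker\Phi$. An integer relation $\sum c_j\chi_j=0$ gives $\sum c_ju_j\in\ker\Phi$. Therefore $(\tau,\sigma)$ acts on the $r$ lines as an element of $T$.

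**Proof of (2).** By Lemma 3.1.3, we must show that $Q(\ell)=\sum\ell'_i\ell_i^2$ is indefinite on $\Lambda^\perp$ for $0\ne\ell'\in\Lambda\cap\Gamma^\perp$. Adding a constant vector to $\ell$ does not change $Q$. So we may drop the condition $\sum\ell_i=0$ and work with the fixed finite set of coordinates that are not free.

As $p,a\to\infty$, the spaces $\Gamma$ and $\Lambda$ converge in their Grassmannians to
$$\Gamma_\infty=\ker\Phi\oplus\langle e_k^+-e_k^-\rangle,\qquad\Lambda_\infty=\Phi^{-1}(0\oplus M_{\mathbb R}\oplus0)\oplus\langle e_k^+-e_k^-\rangle.$$
Indefiniteness is an open condition. By compactness of the unit sphere, it suffices to treat the limit.

A vector $\ell'\in\Lambda_\infty\cap\Gamma_\infty^\perp$ is supported on the basic coordinates. It is the pull-back by $\Phi$ of a linear form, whose last two components we call $\varphi,\psi\in M_{\mathbb R}^*$. Its coordinates sum to zero on each group, so
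$$\ell'_{j3}=\tfrac13(2\psi-\varphi)(\chi_j),\qquad\ell'_{j5}=-\ell'_{j4}=\tfrac12\psi(\chi_j).$$
Moreover $\sum(\ell'_{j3}+\ell'_{j5})\chi_j=0$, which gives $7\psi=2\varphi$. Hence $\psi(\chi_j)\ne0$ for some $j$.

For $s\in\mathbb R$, let $\ell\in\Lambda_\infty^\perp$ be the pull-back of the form $(s\,{\epsilon'_j}^*,0,\psi)$. Then $Q(\ell)=\psi(\chi_j)^2s+\text{const}$, which takes both signs. ∎

From now on $F'$, $\mathbb T'$ and $\mathbb S$ are fixed. Let $\mathcal P\subset\mathfrak t'^*$ be the moment polytope of $F'$. Its Duistermaat–Heckman measure is the push-forward of $\nu$, and we also denote it by $\nu$. For a function $w$ on $\mathcal P$, put
$$\mathbf b(w)=\int x\,w(x)\,d\nu\in\mathfrak t'^*.$$

## 4. Twisting over a base

### 4.1. A class of bases

Let $Z=\prod\mathbb P^{k_i}$, with hyperplane classes $h_i$. A *link* consists of a nonempty set $I_t$ of factors and two positive integers $s_t,N_t$. We require that $s_t=1$ if $|I_t|\ge2$. We also require that $N_t$ be at least the number of monomials $\sigma_J$ of class $\sum_{I_t}h_i$.

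Given $e$ links, define $Y\subset Z\times\prod_t\mathbb P^{N_t}$ by the equations
$$f_t=\sum_J\zeta_{t,J}\,\sigma_J=0,$$
where the $\zeta_{t,J}$ are some of the coordinates of $\mathbb P^{N_t}$. This is a fibre product of projective bundles over $Z$.

Let $H_t$ be the hyperplane class of $\mathbb P^{N_t}$. Choose integers $\alpha_i$ and integral cocharacters $\ell_i\in\mathfrak s$. For $x\in\mathcal P$ put
$$L_x=\sum(\alpha_i+\ell_i(x))h_i+\sum s_tH_t.$$
We call these data *admissible* if the following hold.

- **(A1)** On $\mathcal P$ we have $\alpha_i+\ell_i\ge1$ and $k_i\ge3(\alpha_i+\ell_i)+7e$. Moreover $N_t\ge5s_t+2e$.
- **(A2)** The factors belonging to no link carry, among their $\ell_i$, a spanning set of $\mathfrak s$ together with its negative.

The *weight* of the data is $w(x)=\mathrm{vol}(L_x)/\mathrm{vol}(L_0)$. Intersecting in the ambient product, we find that $w$ is proportional to
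$$\prod_t\Big(1+\frac{s_t}{N_t}\sum_{i\in I_t}\frac{\partial}{\partial\alpha_i}\Big)\prod_i(\alpha_i+\ell_i)^{k_i}.\tag{2}$$

**Lemma 4.1.1.** *For admissible data, $A_Y(E)\ge3S_{L_x}(E)$ for all $x\in\mathcal P$ and all divisors $E$ over $Y$.*

*Proof.* Let $\omega_i,\omega_t$ be the Fubini–Study forms $i\partial\bar\partial\log|\cdot|^2$ of the factors. Put $\omega=\sum(\alpha_i+\ell_i(x))\omega_i+\sum s_t\omega_t$. Let $v=(v_Z,(v_t))$ be tangent to $Y$. We measure its components with the unscaled forms.

By the Gauss equation, $\mathrm{Ric}_Y(v,\bar v)$ is the ambient Ricci curvature minus $e$ bisectional curvatures and minus $|\mathrm{II}(v,\cdot)|^2$. Each of these bisectional curvatures is at most $2(|v_Z|^2+\sum|v_t|^2)$.

The $\zeta_t$-part of $\sqrt{s_t}\,df_t$ has $\omega$-norm one, and these parts are mutually orthogonal. So the Gram matrix of the $\sqrt{s_t}\,df_t$ is at least the identity. This gives
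$$|\mathrm{II}(v,\cdot)|^2\le\sum_ts_t\,|\nabla df_t(v,\cdot)|_\omega^2 .$$
In unitary affine coordinates centred at the point,
$$\nabla df_t(v,v')=\langle v'_t,d\sigma(v)\rangle+\langle v_t,d\sigma(v')\rangle+\langle\zeta_t,d^2\sigma(v,v')\rangle,$$
where $|\zeta_t|=1$ and $|d\sigma(v)|\le|v_Z|$. Also $|d^2\sigma(v,v')|\le\sqrt2\,|v_Z||v'_Z|$, and $d^2\sigma=0$ when $|I_t|=1$. Since $s_t=1$ in the other case,
$$s_t|\nabla df_t(v,\cdot)|_\omega^2\le5|v_Z|^2+2s_t|v_t|^2.$$
Therefore
$$\mathrm{Ric}_Y\ge\sum(k_i+1-7e)\omega_i+\sum(N_t+1-2e-2s_t)\omega_t\ge3\omega.$$
We conclude by (V5) for rational $x$, and by continuity in general. ∎

### 4.2. Cancelling the Futaki invariant

We use Kamke's theorem [Ka]. *For $c\ge2$ there are positive integers $N_c,A_c$ and constants $i_1>0$, $0<i_j<J_j$ with the following property. Let $Z_1,\dots,Z_c$ be multiples of $A_c$ with $Z_1>i_1$ and $i_jZ_1^j<Z_j<J_jZ_1^j$ for $j\ge2$. Then the system $\sum_{\iota=1}^{N_c}X_\iota^j=Z_j$, $1\le j\le c$, is solvable in nonnegative integers.*

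After rescaling, we obtain a nonempty open set $\mathcal K\subset\mathbb R^c$ with this property: each rational point of $\mathcal K$ is the list of the first $c$ power sums of $N_c$ rational numbers $\vartheta_\iota\in[0,\frac12)$.

**Proposition 4.2.1.** *For every $\varepsilon>0$ there are admissible data with $|w-1|<\varepsilon$ on $\mathcal P$ and $\mathbf b(w)=0$.*

*Proof.* **Step 1: a Gaussian solution.** Put $\mathfrak a=\mathfrak t'\cap\mathfrak s^\perp$. For integral $\ell\in\mathfrak s$, consider the vectors $\mathbf b(\ell^2)|_{\mathfrak a}$. By Proposition 3.2.1(2), they lie in no closed half-space of $\mathfrak a^*$. So we can choose integral $\ell_1,\dots,\ell_q$ spanning $\mathfrak s$ for which these vectors span $\mathfrak a^*$ and are balanced.

For $\xi\in\mathfrak s$ and $\rho\in\mathbb R^q$, put $G_{\xi,\rho}=\exp(\xi-\sum\rho_i\ell_i^2)$. The map $(\xi,\rho)\mapsto\mathbf b(G_{\xi,\rho})$ vanishes at the origin. By Lemma 3.1.3, its differential there is onto, and the kernel contains a vector with all $\rho_i>0$. So the map has regular zeros with all $\rho_i>0$ arbitrarily near the origin. Fix one of them, giving a function $G_0$ with $|G_0-1|<\varepsilon/2$.

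**Step 2: spanning polynomials.** We find integral $\mu_1,\dots,\mu_c\in\mathfrak s$, with $c\ge2$, such that the vectors $\mathbf b(G_0e_j(\mu))$, $1\le j\le c$, span $\mathfrak t'^*$. Here $e_j$ is the elementary symmetric polynomial.

Let $0\ne\ell'\in\mathfrak t'$. The push-forward of $\ell'G_0\nu$ to $\mathfrak s^*$ is absolutely continuous and compactly supported. It is nonzero, because the zero in Step 1 is regular. So it remains nonzero after multiplication by any nonzero polynomial, and then it has a nonzero moment.

It follows that any product $\Pi$ of nonzero integral linear forms divides a longer such product $\Pi'$ with $\int\ell'\Pi'G_0\,d\nu\ne0$. By induction on the dimension of the span, we get a sequence $\mu_1,\dots,\mu_c$ for which the vectors $\mathbf b(G_0\mu_1\cdots\mu_j)$ span. Now replace $\mu_i$ by $R^{c-i}\mu_i$, with $R$ large. After rescaling, $e_j(\mu)$ is then close to the original product $\mu_1\cdots\mu_j$. This gives the required forms.

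**Step 3: a linear family of weights.** Let $\alpha$ be a large integer and $k=4\alpha$. Take the following factors and links.

- Take $c$ factors $\mathbb P^k$ with coefficients $\alpha+\mu_j$.
- Take $N_c$ factors $\mathbb P^k$ with coefficient $1$, which we call *auxiliary*.
- For each $j$, take a link consisting of the $j$-th factor and all the auxiliary ones. It has $s_t=1$ and a fixed large $N_t=1/\gamma$.
- For each $\vartheta_\iota\ne0$, take a link consisting of the $\iota$-th auxiliary factor alone, with $s_t/N_t=\vartheta_\iota/(k(1-\vartheta_\iota))$.

In the last case we scale $s_t$ and $N_t$ up as needed. Since $e\le c+N_c$, condition (A1) holds for large $\alpha$.

Put
$$g(\tau)=(1+\tau)^{kN_c}\prod_\iota\Big(1-\frac{\vartheta_\iota\tau}{1+\tau}\Big).$$
This polynomial has positive coefficients. By (2), the weight is proportional to
$$\prod_j(\alpha+\mu_j)^{k-1}\sum_{i=0}^c\theta_i\,e_i(\alpha+\mu_1,\dots,\alpha+\mu_c),\qquad\theta_i=(\gamma k)^{c-i}\big((1+\gamma\partial_\tau)^ig\big)(0)>0.$$
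Normalizing at the origin, the weight is
$$w_\eta=\prod_j\Big(1+\frac{\mu_j}{\alpha}\Big)^{k-1}\Big(1+\sum_{i=1}^c\eta_ie_i(\mu)\Big),\qquad0<\eta_i\le\alpha^{-i}.$$

Pass successively from the first $c$ power sums of the $\vartheta_\iota$ to the $c$-jet of $g$, then to $(\theta_1,\dots,\theta_c)$, then to $\eta$. The first two maps are triangular and invertible, and the third is projective. All are defined over $\mathbb Q$. Hence there is a nonempty open set $\Omega_\alpha\subset\mathbb R^c$ all of whose rational points $\eta$ are attained. As $\alpha\to\infty$, the functions $w_\eta$ with $\eta\in\Omega_\alpha$ converge uniformly to $\exp(4\sum\mu_j)$.

**Step 4: an exact solution.** Fix $\alpha$ large and a point $\eta^*\in\Omega_\alpha$. The zero of Step 1 is regular, and $\sum\mu_j\in\mathfrak s$. So there is a Gaussian $G^*=G_{\xi,\rho}$, with all $\rho_i>0$, such that $\mathbf b(G^*w_{\eta^*})=0$ and $G^*w_{\eta^*}$ is as close to $G_0$ as we wish. By Step 2, the affine map $\eta\mapsto\mathbf b(G^*w_\eta)$ is onto.

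Write $\xi=\sum\xi_i\ell_i$, and let $B$ be a large integer. Add factors $\mathbb P^{k_i^\pm}$ belonging to no link, with coefficients $B\pm\ell_i$, where $k_i^\pm=\rho_iB^2\pm\xi_iB/2+O(1)$. Then (A1) and (A2) hold. The weight is multiplied by
$$G_B=\prod_i(1+\ell_i/B)^{k_i^+}(1-\ell_i/B)^{k_i^-},$$
which tends to $G^*$ uniformly as $B\to\infty$.

For $B$ large, the affine map $\eta\mapsto\mathbf b(G_Bw_\eta)$ is onto and has a zero near $\eta^*$. Its coefficients are rational by Lemma 3.1.3. So it has a rational zero near $\eta^*$, and this zero gives the required data. ∎

### 4.3. Stability of the total space

Take $\delta>1$ from (V2) for $F'$. Choose $\varepsilon>0$ so small that
$$\kappa=1-(1+3\varepsilon)(1+\varepsilon)/\delta>0\quad\text{and}\quad\varepsilon<\tfrac14.$$
Fix data as in Proposition 4.2.1.

For a character $u$ of $\mathbb T'$, put $\mathcal L_u=\sum\langle\ell_i,u\rangle h_i$. These line bundles define a principal $\mathbb S$-bundle over $Y$. Let $\pi:\mathcal X\to Y$ be the associated bundle with fibre $F'$.

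By (A1), the class $-K_Y-L_0$ is very ample. Choose a smooth divisor $D\in|-2K_Y-2L_0|$, and put $\Delta=\frac12\pi^*D$. Let $R_{m,u}$ be the weight spaces of $H^0(F',-mK_{F'})$. Then
$$H^0\big(\mathcal X,-m(K_{\mathcal X}+\Delta)\big)=\bigoplus_uR_{m,u}\otimes N_{m,u},\qquad N_{m,u}=H^0(Y,mL_{u/m}).$$
The coefficients of each $L_x$ are at least $1$, so $(\mathcal X,\Delta)$ is log Fano.

**Proposition 4.3.1.** *The pair $(\mathcal X,\Delta)$ is K-polystable.*

The proof adapts the method of Zhuang's product theorem [Zh1]; see also [AZ].

*Proof.* Put $n_{m,u}=\dim N_{m,u}$ and $d_m=\sum n_{m,u}\dim R_{m,u}$. By Riemann–Roch, $n_{m,u}$ is asymptotically proportional to $w(u/m)$, uniformly in $u$. So for large $m$, the ratio of any two $n_{m,u}$ is at most $1+3\varepsilon$. Moreover
$$b_m=\frac1{md_m}\sum_un_{m,u}\dim R_{m,u}\cdot u\longrightarrow0,$$
because $\mathbf b(w)=0$.

**Step 1: an estimate on the fibre.** Consider a family of nonzero eigensections of $-mK_{F'}$ with $n_{m,u}\dim R_{m,u}$ members of weight $u$. Assume that at most $n_{m,u}\dim U$ of them lie in any given subspace $U\subset R_{m,u}$. Let $C$ be the sum of their divisors, divided by $md_m$. We call such a divisor $C$ *good*.

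For every invariant valuation we have $v(C)\le(1+3\varepsilon)S_m(v)$. Let $v$ be invariant and divisorial, and let $\xi$ be given by (V2). By (1) and (V3), for $m$ large,
$$A(v)-v(C)=A(v_\xi)-v_\xi(C)+\langle b_m,\xi\rangle\ge\kappa A(v_\xi)-|b_m||\xi|.\tag{3}$$

In a fixed very ample degree, the values of any valuation on nonzero sections lie between $0$ and a fixed multiple of its log discrepancy. Applying (1) in that degree gives $|\xi|\le C_0(A(v)+A(v_\xi))$, with $C_0$ independent of $v$. So for large $m$,
$$v(C)\le(1+\varepsilon_m)A(v),\qquad\varepsilon_m=C_0|b_m|\to0.$$
Since $C$ is invariant, the pair $(F',C/(1+\varepsilon_m))$ is log canonical.

**Step 2: restriction to a fibre.** Let $v$ be a $\mathbb T'$-invariant divisorial valuation on $\mathcal X$. Its restriction to $\mathbb C(Y)$ is either trivial or equal to $c\cdot\mathrm{ord}_E$, where $E$ is a smooth divisor on a smooth model $Y'$ of $Y$. In the trivial case put $Y'=E=Y$, and give $N_{m,u}$ the trivial filtration. Otherwise, filter $N_{m,u}$ by $\mathrm{ord}_E$.

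Choose a basis of each $R_{m,u}\otimes N_{m,u}$ compatible with both this filtration and $v$. The resulting basis type divisor $C_m$ satisfies $v(C_m)=S_m(v)$. On $\mathcal X'=\mathcal X\times_YY'$, write its pull-back as $a_m\pi^*E+C'_m$, where $C'_m$ does not contain $\pi^*E$. In the trivial case $C'_m=C_m$.

We claim that $C'_m$ restricts to a good divisor on the fibre over a general point of $E$. Indeed, the leading terms of order $j$ form a basis of $R_{m,u}\otimes\mathrm{gr}^jN_{m,u}$. Suppose that some of them span a space of rank $\varrho$ over $\mathbb C(E)$. A suitable projection to $\varrho$ coordinates is injective on that space. So there are at most $\varrho\dim\mathrm{gr}^jN_{m,u}$ such terms. Ranks are preserved at a general point of $E$, and summing over $j$ proves the claim.

**Step 3: the case $c>0$.** By Step 1 and inversion of adjunction, the pair $(\mathcal X',\pi^*E+C'_m/(1+\varepsilon_m))$ is log canonical over the generic point of $E$. Put $A_E=A_{Y,D/2}(E)$. Then $A_{\mathcal X,\Delta}(v)=A_{\mathcal X'}(v)+c(A_E-1)$, and we obtain
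$$S_m(v)\le ca_m+(1+\varepsilon_m)\big(A_{\mathcal X,\Delta}(v)-cA_E\big).$$

The number $a_m$ is an average over $u$ of the mean value of $\mathrm{ord}_E/m$ on a compatible basis of $N_{m,u}$. When $u/m\to x$, this mean has upper limit at most $S_{L_x}(E)$. To see this, compare $L_{u/m}$ with a slightly larger rational ample class. By Lemma 4.1.1, $\limsup a_m\le A_Y(E)/3$.

Since $D$ is smooth, $A_E\ge A_Y(E)/2$. Hence $\beta(v)\ge cA_Y(E)/6>0$.

**Step 4: the case where $v$ is trivial on $\mathbb C(Y)$.** Realize $v$ by a smooth divisor on an equivariant smooth model of $\mathcal X$. A component of its intersection with a very general fibre defines an invariant valuation $v'$ on $F'$. It satisfies $A(v')=A(v)$ and $v'(C_m|_{F'})=S_m(v)$ for all $m$.

Letting $m\to\infty$ in (3) gives $\beta(v)\ge\kappa A(v'_\xi)\ge0$. If $\beta(v)=0$, then $v'_\xi$ is trivial, so $v'$ vanishes on invariant rational functions. This holds on very general fibres. Hence $v$ is trivial on $\mathbb C(\mathcal X)^{\mathbb T'}$, and so it is of the form $\mathrm{wt}_{\xi'}$. We conclude by (V1). ∎

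## 5. Applications

### 5.1. Proof of Theorem 1.2.1

Let $\hat Y\to Y$ be the double cover branched along $D$, and put $X=\mathcal X\times_Y\hat Y$. This is a smooth Fano manifold. It is KE by Proposition 4.3.1 and (V4).

**Cohomology.** The direct image of $\Theta_{\hat Y}$ is $\Theta_Y(-\log D)\oplus\Theta_Y(K_Y+L_0)$. The first summand has no sections, because $K_Y+D$ is ample by (A1). The second has none by Wahl's theorem [Wa], since $Y$ is not a projective space. So $H^0(\hat Y,\Theta)=0$.

The direct images of $\Theta_{X/\hat Y}$ are
$$R^0=\mathrm{Lie}\,\mathbb T'\otimes\mathcal O,\qquad R^1=\bigoplus_uH^1(F',\Theta)_u\otimes\mathcal L_u.$$
Suppose that $u$ is nontrivial on $\mathbb S$. By (A2), $\mathcal L_u$ is negative on a covering family of curves, so it has no sections. If $u$ is trivial on $\mathbb S$, then $\mathcal L_u$ is trivial.

As $\hat Y$ is Fano, we conclude that $\mathrm{Aut}^0(X)=\mathbb T'$. We also obtain an exact sequence
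$$0\to H^1(F',\Theta)^{\mathbb S}\to H^1(X,\Theta)\to H^1(\hat Y,\Theta).$$
The torus acts trivially on the last term. By Proposition 3.2.1, $H^1(X,\Theta)=V\oplus\mathbb C^N$, where $\mathbb C^N$ is the $\mathbb T'$-fixed part.

**The other components of $\mathrm{Aut}(X)$.** Consider a class in $H^2(F')$ of degree zero on the closures of all orbits of one-parameter subgroups of $\mathbb T'$. It has the same weight at all fixed points. By equivariant deformation, so does the corresponding class $\mathcal O(d_1,d_2,d_3)$ on $F$.

The coordinate points $(e_i,e_j,e_k)$ with $i\ne j\ne k$ lie on $F$, and their weights are $d_1e_i-ad_2e_j+abd_3e_k$. Varying $i,j,k$ among the free coordinates gives $d_1=d_2=d_3=0$.

Thus the classes pulled back from $\hat Y$ are characterized by the action of $\mathrm{Aut}^0(X)$. Consequently every automorphism of $X$ maps fibres to fibres. Its action on $V$ is that of the induced element of $\mathrm{Aut}(F')$, so it is given by an element of $T$.

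The group $\mathrm{Aut}(X)$ acts on $\mathbb C^N$ through a finite group. Replace $X$ by $X_t$, for a general small $t\in\mathbb C^N$. The stabilizer of $t$ contains $\mathbb T'$ and acts trivially on $\mathbb C^N$. By Theorem 2.1.1, the manifold $X_t$ has all the required properties. ∎

### 5.2. Proof of the corollaries

Corollary 1.2.3 follows from Theorem 2.1.1(1). For its last assertion, let $\mathbb C^*$ act on $V$ with all weights equal to $1$.

By Theorem 2.1.1(3), the germ of the moduli space at $X$ is that of $(V/\!/T)\times\mathbb C^N$. It remains to recall, following Hochster [Ho], why every normal toric singularity has this form.

After splitting off a torus factor, embed the monoid of the singularity in $\mathbb N^k$ by its facet functionals. It is then cut out by linear equations and by congruences $\sum c_iy_i\equiv0\pmod d$, with $c_i\ge0$. Each congruence can be replaced by the equation $\sum c_iy_i=dy'$, in a new variable $y'\in\mathbb N$. So the monoid is the intersection of some $\mathbb N^r$ with a rational linear subspace. This is the monoid of invariant monomials of a torus representation.

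The weights $(1,1,-1,-1,-1)$ give the cone over the Segre embedding of $\mathbb P^1\times\mathbb P^2$, which is not $\mathbb Q$-Gorenstein. This proves Corollary 1.2.2. ∎

### 5.3. The example of dimension 27

We prove Theorem 1.1.1. Let $X_0$ be the member with $g_j=x_j^4$ and $h=0$. Then $-K_{X_0}=\mathcal O(5,6,14)$. The group
$$G=\mathrm{SL}_6\times\big((\mathbb C^*)^{10}/\mathbb C^*\rtimes\mathfrak S_{10}\big)\times\mathbb C^*$$
acts on $X_0$, the last factor scaling $y'$.

**The Futaki invariant.** Grade the anticanonical sections by their degree $m\gamma$ in $y'$. Each graded piece is a tensor product of spaces of sections on the hypersurfaces $\sum s_iy'_i=0$ and $\sum x_j^4y_j=0$. So the Duistermaat–Heckman density of the last factor of $G$ is
$$\gamma^4(\gamma+5)\cdot(14-\gamma)^8(62-4\gamma),\qquad0\le\gamma\le14.$$
By adjunction, the canonical origin is $\gamma=5$. Put $t=\gamma-5$.

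For the beta density $\gamma^4(14-\gamma)^8$, the first three moments of $t$ are $0,\ 3,\ \frac32$. The remaining factor is $420+2t-4t^2$. So the barycentre is proportional to $2\cdot3-4\cdot\frac32=0$, and the Futaki invariant of the last factor vanishes.

**Stability.** Let $v$ be a $G$-invariant divisorial valuation. Twisting by the last factor does not change $\beta(v)$. So we may assume that $\min v(y_j)=\min v(y'_i)$. If $v$ is now trivial, then the original valuation was some $\mathrm{wt}_\xi$.

Otherwise, by $\mathfrak S_{10}$-invariance, the centre of $v$ meets the open set where $y'\ne0$ and no $x_j$ or $y_j$ vanishes. The monomials $x_j^4y_j$ map this set smoothly to an open subset of $\mathbb P^8$, and the fibres are $G^0$-orbits. So $v$ is the pull-back of a valuation $\bar v$ on $\mathbb P^8$ with the same log discrepancy.

Each weight space in degree $m$ is a product of three things: a representation of $\mathrm{SL}_6$, a monomial in $x,y$, and $H^0(\mathbb P^8,\mathcal O(d))$ with $d\le6m/4$. Since $\mathbb P^8$ is K-semistable,
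$$S(v)\le\tfrac32S_{\mathcal O(1)}(\bar v)\le\tfrac16A(v).$$
By (V1), $X_0$ is KE.

**The general member.** As in Lemma 3.1.1, a vector field on $X_{g,h}$ comes from the ambient product. The first equation singles out the subspace $y'=0$. So the $\mathbb P^9$-component of the field preserves the span of the $g_j$.

The stabilizer in $\mathrm{PGL}_{10}$ of the span of the $x_j^4$ has the diagonal torus as its identity component. This torus acts faithfully on the normal slice to the orbit. By Luna's slice theorem, a general span has finite stabilizer. So for general $g$, the $\mathbb P^9$-component vanishes. The sixteen quartics $g_j,h_i$ are independent, so the $\mathbb P^{15}$-component vanishes too, and then so does the $\mathbb P^5$-component.

Finally, scaling $h$ gives a test configuration of $X_{g,h}$ with central fibre $X_{g,0}$. It is not a product, since $X_{g,0}$ has a nonzero vector field. The manifold $X_{g,0}$ is a $\mathbb C^*$-equivariant deformation of $X_0$, so the Futaki invariant of the test configuration is zero. Hence the general $X_{g,h}$ is not K-polystable, and it has no KE metric. ∎
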